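\documentclass[10pt]{article}
\usepackage[margin=2.3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\F}{\mathbb F}
\newcommand{\Fc}{\mathcal F}
\newcommand{\Gc}{\mathcal G}
\newcommand{\Ec}{\mathcal E}
\newcommand{\Pc}{\mathcal P}
\newcommand{\dd}{\mathrm d}
\newcommand{\w}{\mathsf w}
\newcommand{\bs}{\mathsf b}
\newcommand{\Ls}{\mathsf L}
\newcommand{\gs}{\mathsf g}
\newcommand{\Ds}{\mathsf D}
\newcommand{\av}{\frac1N\sum_{i=1}^N}
\newcommand{\cl}{\mathrm{cl}}
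\newcommand{\ol}{\mathrm{ol}}
\newcommand{\eps}{\varepsilon}

\title{Closed--loop games on networks with common noise: equivalence of formulations and quantitative limit theory without monotonicity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider $N$--player stochastic differential games with common noise, in which heterogeneous players interact through the states and controls of their neighbours in a weighted network $\xi$. Set $\kappa^2:=N^{-1}\sum_{i,j}\xi_{ij}^2$, so that $\kappa=D^{-1/2}$ on a $D$--regular graph. For every strategy profile, we prove that the best--response values of the closed--loop, open--loop and McKean--Vlasov formulations agree, on average over the players, up to $C\kappa\log(e/\kappa)$. We deduce a non--asymptotic limit theory: the local empirical measures of any closed--loop $\eps$--Nash equilibrium solve the mean--field game on the network up to an error $\eps+C\kappa\log(e/\kappa)$, and a converse holds. We need no monotonicity, convexity or smallness condition, no regularity of the strategies, and no graph limit. The rate is optimal up to the logarithm, and the condition $\kappa\to0$ is necessary. The proof rests on a bound for the Gaussian width of the solutions of a system of stochastic Hamilton--Jacobi--Bellman equations.
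\end{abstract}

\section{Introduction}

This paper is about the following game. Fix a horizon $T>0$ and an $N\times N$ stochastic matrix $\xi$. The state of player $i$ evolves according to
\begin{equation}\label{eq:SDE}
\dd X^i_t=b^i(t,X^i_t,\mu^i_t,\alpha^i_t)\dd t+\dd W^i_t+\sigma_0\dd B_t,\qquad
\mu^i_t:=\sum_{j=1}^N\xi_{ij}\,\delta_{(X^j_t,\alpha^j_t)},
\end{equation}
where $W^1,\dots,W^N$ and the common noise $B$ are independent Brownian motions. She chooses her control $\alpha^i$ so as to maximise
\begin{equation}\label{eq:J}
J^i:=\E\bigg[\int_0^TL^i(t,X^i_t,\mu^i_t,\alpha^i_t)\dd t+g^i(X^i_T,\mu^i_T)\bigg].
\end{equation}
When the weights $\xi_{ij}$ are small, one expects that she may treat $\mu^i$ as exogenous, and that $\mu^i$ is close to an average of conditional laws. This is the premise of the theory of mean--field games of Lasry and Lions \cite{LL} and Huang, Malham\'e and Caines \cite{HMC}.

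\medskip
For a single planner and $\xi_{ij}=1/N$, such a description was justified by Lacker \cite{La17} and, with common noise, by Djete, Possama\"i and Tan \cite{DPT}. They established two facts: the formulations of the control problem are equivalent, and the $N$--particle problem converges to the McKean--Vlasov one. Optimal rates have since been obtained without convexity by Daudin, Delarue and Jackson \cite{DDJ} and Munoz \cite{Mu}, and Jackson and Lacker \cite{JL} treat convex problems on networks. We take up the two questions of \cite{DPT} for competing players. Here the formulations really differ at finite $N$. In closed loop, the other players watch the state of a deviator, and nothing limits the sensitivity of their reaction.

\medskip
Two kinds of results are available for closed--loop equilibria. The first kind is quantitative and relies on a structural condition that makes the equilibrium unique and stable. Cardaliaguet, Delarue, Lasry and Lions \cite{CDLL} use a smooth solution of the master equation under monotonicity. Possama\"i and Tangpi \cite{PT} use the stability of backward SDEs, and Jackson and M\'esz\'aros \cite{JM} use displacement monotonicity. The second kind needs no such condition, but relies on compactness and gives no rate. Following the open--loop results of Lacker \cite{La16} and Fischer \cite{Fi}, Lacker \cite{La20} proved that limits of closed--loop equilibria are weak mean--field equilibria. Lacker and Le Flem \cite{LLF} added common noise, and Djete \cite{Dj23} added separable interactions through the controls and compared the open--loop and closed--loop limits.

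\medskip
On networks, Delarue \cite{De} and Lacker and Soret \cite{LS} study linear--quadratic models, and Djete \cite{Dj26} treats graphon--type interactions. The work closest to ours is that of Cirant, Jackson and Redaelli \cite{CJR}, who compare closed--loop, open--loop and distributed equilibria non--asymptotically, under semi--monotonicity. To our knowledge, no quantitative result is known for general games, even on the complete graph, and not even a qualitative one is known on general sparse networks.

\medskip
We provide both. The relevant parameter is
\begin{equation}\label{eq:kappa}
\kappa:=\bigg(\frac1N\sum_{i,j=1}^N\xi_{ij}^2\bigg)^{1/2}\in[N^{-1/2},1],\qquad\text{and we set}\qquad r(\kappa):=\kappa\log(e/\kappa).
\end{equation}
The condition $\kappa\to0$ is that of Basak and Mukherjee \cite{BM} for Potts models, and it also appears in \cite{JL}. On regular graphs it says that the degree diverges, however slowly. Theorem \ref{thm:equiv} shows that against an arbitrary profile, the three formulations give the same best--response values up to an average error $Cr(\kappa)$. Theorem \ref{thm:limit} turns this into a two--way correspondence between approximate Nash equilibria and approximate mean--field equilibria. The coefficients may depend on the joint law of states and controls, with no separability. Unlike \cite{DPT}, we work with bounded Markovian coefficients on the torus and with constant volatilities, the idiosyncratic one being non--degenerate.

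\medskip
The heuristic behind the result is familiar in economics: a noisy aggregate cannot respond to many players at once, see Fudenberg, Levine and Pesendorfer \cite{FLP} and Al-Najjar and Smorodinsky \cite{AS}. There are two obstacles to using it here. Each player faces her own aggregate. Moreover, her value depends on this aggregate through arbitrarily deep compositions of conditional expectations and maximisations, in a filtration over which we have no control. We handle both obstacles by measuring a random vector by the Gaussian width of the support of its law. This quantity does not increase under any conditional expectation, and it is stable under Lipschitz maps applied player by player. It therefore propagates through the stochastic Hamilton--Jacobi--Bellman equations of Peng \cite{Pe}. We then prove that It\^o's formula remains approximately valid, in expectation, for anticipating random fields of small width. The calculus of widths is borrowed from learning theory, see Bartlett and Mendelson \cite{BaMe}, and its relevance to mean--field approximations was shown for Gibbs measures by Eldan \cite{El}. We also use a convex comparison of martingales in the spirit of Hajek \cite{Ha}.

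\medskip
Section \ref{sec:form} defines the three formulations, Section \ref{sec:main} states the results, and Section \ref{sec:proofs} proves them. The examples showing optimality are in the appendix.

\paragraph*{Notations}
$(i)$ Functions on $\T^d:=\R^d/\mathbb Z^d$ are identified with periodic functions on $\R^d$. We write $[\psi]_{1/2}$ for the $1/2$--H\"older seminorm, $\Pc(E)$ for the set of Borel probability measures on $E$, and $\langle\psi,\mu\rangle:=\int\psi\,\dd\mu$. For a family of measures $m=(m^j)_{j\le N}$, we set $(\xi m)^i:=\sum_j\xi_{ij}m^j$.

\smallskip\noindent
$(ii)$ The heat kernel of $\frac12\Delta$ on $\R^d$ is $p_t$, and $P_t\psi:=p_t*\psi$. The stochastic exponential is $\Ec(\cdot)$. On $[0,T]$ we use the measure $\pi(\dd t):=\dd t+\delta_T(\dd t)$.

\smallskip\noindent
$(iii)$ The letter $C$ denotes a constant that depends only on $d$, $T$ and the constant $K$ of Assumption \ref{ass}. It may change from line to line.

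\section{The game and its different formulations}\label{sec:form}

Let $A$ be a compact subset of a Euclidean space, let $a_0\in A$ and $E:=\T^d\times A$. Let $\sigma_0$ be any matrix with $d$ rows, possibly zero, and let $m^1_0,\dots,m^N_0$ be initial laws on $[0,1)^d$. Fix any sequence of $1$--Lipschitz functions $\phi_k:E\to[-1,1]$, and set
\[
\rho(\mu,\mu'):=\sum_{k\ge1}k^{-2}\big|\langle\phi_k,\mu-\mu'\rangle\big|,\qquad\mu,\mu'\in\Pc(E).
\]

\begin{assumption}\label{ass}
There is a constant $K\ge1$ with the following properties.

$(i)$ The entries of $\xi$ are non--negative, $\sum_j\xi_{ij}=1$ for all $i$, and $\sum_i\xi_{ij}\le K$ for all $j$.

$(ii)$ The maps $(b^i,L^i):[0,T]\times\T^d\times\Pc(E)\times A\to\R^d\times\R$ and $g^i:\T^d\times\Pc(E)\to\R$ are Borel, bounded by $K$, continuous in $a$, and $K$--Lipschitz in $(x,\mu)$ when $\Pc(E)$ is equipped with $\rho$.
\end{assumption}

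\begin{remark}
If the $\phi_k$ and the constants span a dense subspace of $C(E)$, then $\rho$ metrises weak convergence. The assumption covers Lipschitz functions of finitely many moments and, taking trigonometric $\phi_k$, smooth functionals of the state distribution. Merely continuous dependence on $\mu$ is treated in Proposition \ref{prop:cont}.
\end{remark}

A \emph{control} is an $A$--valued progressively measurable process. By convention every control equals $a_0$ at time $T$, so that terminal rewards involve the states only.

\begin{definition}
A \emph{play} consists of a filtered probability space $(\Omega,\Fc,\F,\PP)$ satisfying the usual conditions, an $\F$--Brownian motion $(W^1,\dots,W^N,B)$, controls $\alpha^1,\dots,\alpha^N$, and an adapted $(\R^d)^N$--valued solution $X$ of \eqref{eq:SDE} whose initial values $X^i_0\sim m^i_0$ are independent.
\end{definition}

The rewards $J^i$ of a play are given by \eqref{eq:J}. The formulations differ in what happens when player $i$ replaces $\alpha^i$ by a control $\beta$. We denote the resulting profile by $\tilde\alpha$.

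\subsection{The closed--loop formulation}

Set $\tilde\mu^j_t:=\sum_l\xi_{jl}\delta_{(X^l_t,\tilde\alpha^l_t)}$ and
\[
\frac{\dd\PP^{i,\beta}}{\dd\PP}:=\Ec\bigg(\sum_{j=1}^N\int_0^\cdot\big(b^j(t,X^j_t,\tilde\mu^j_t,\tilde\alpha^j_t)-b^j(t,X^j_t,\mu^j_t,\alpha^j_t)\big)\cdot\dd W^j_t\bigg)_T.
\]
The closed--loop value of player $i$ is
\[
V^i_\cl:=\sup_\beta\E^{\PP^{i,\beta}}\bigg[\int_0^TL^i(t,X^i_t,\tilde\mu^i_t,\beta_t)\dd t+g^i(X^i_T,\tilde\mu^i_T)\bigg].
\]

\begin{remark}
Suppose that each $\alpha^j$ is a non--anticipative Borel function of the path of $(X,B)$. By Girsanov's theorem this defines a play on the filtration of $(X,B)$, and $\PP^{i,\beta}$ gives the law of the system after player $i$ has changed her feedback. So $V^i_\cl$ is the usual closed--loop best--response value. If the feedbacks depend on $X$ only, then observing $B$ does not help the deviator, since an optimal deviation is given by a backward SDE in the filtration of $X$. A larger filtration $\F$ allows for additional public signals.
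\end{remark}

\subsection{The open--loop formulation}

Now keep $\PP$, the noises, the initial values and the processes $(\alpha^j)_{j\ne i}$ fixed. Let $\tilde X$ be the unique solution of \eqref{eq:SDE} with the controls $\tilde\alpha$. The open--loop value $V^i_\ol$ is the supremum over $\beta$ of the reward \eqref{eq:J} computed along $(\tilde X,\tilde\alpha)$. The two \emph{regrets} of a play are
\[
\eps_\cl:=\av\big(V^i_\cl-J^i\big),\qquad\eps_\ol:=\av\big(V^i_\ol-J^i\big).
\]
A closed--loop $\eps$--Nash equilibrium satisfies $\eps_\cl\le\eps$, and likewise in open loop.

\subsection{The McKean--Vlasov formulation}

An \emph{environment} $\nu=(\nu^i)_{i\le N}$ is a family of $\Pc(E)$--valued progressively measurable processes, on a filtered space $(\Omega,\Fc,\F,\PP)$ carrying an $\F$--Brownian motion $B$. We extend this space, as a product, by independent private variables $(\bar X^i_0,\bar W^i,U^i)_{i\le N}$. Here $\bar X^i_0\sim m^i_0$, $\bar W^i$ is a Brownian motion, and $U^i$ is uniform on $[0,1]$. A \emph{distributed control} $\beta^i$ is a control for the filtration $\Fc_t\otimes\sigma(\bar X^i_0,U^i,\bar W^i_{t\wedge\cdot})$. It defines
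\begin{gather*}
\dd\bar X^i_t=b^i(t,\bar X^i_t,\nu^i_t,\beta^i_t)\dd t+\dd\bar W^i_t+\sigma_0\dd B_t,\qquad m^i_t:=\mathrm{Law}\big(\bar X^i_t,\beta^i_t\,\big|\,\Fc_t\big),\\
\bar J^i(\nu,\beta^i):=\E\bigg[\int_0^TL^i(t,\bar X^i_t,\nu^i_t,\beta^i_t)\dd t+g^i(\bar X^i_T,\nu^i_T)\bigg],\qquad\bar V^i(\nu):=\sup_{\beta^i}\bar J^i(\nu,\beta^i).
\end{gather*}
These representative players have no influence on $\nu$, and they are conditionally independent given $\Fc_T$. The process $m^i$ is obtained by integrating out the private variables, so $m^i_t$ is also the conditional law given $\Fc_T$.

\begin{definition}
For two environments on the same space, set $\Ds(\nu,\nu'):=\av\E\int\rho(\nu^i_t,\nu'^i_t)\pi(\dd t)$. The \emph{equilibrium gap} of $\nu$ and $\beta=(\beta^i)_{i\le N}$ is
\[
\Gc(\nu,\beta):=\av\big(\bar V^i(\nu)-\bar J^i(\nu,\beta^i)\big)+\Ds(\nu,\xi m).
\]
The pair $(\nu,\beta)$ is a \emph{mean--field equilibrium} if $\Gc(\nu,\beta)=0$.
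\end{definition}

The first term measures the defect of optimality and the second the defect of consistency. As for the weak solutions of \cite{CDL,DPT}, the filtration $\F$ may be larger than that of $B$. Without uniqueness this cannot be avoided, see \cite{La16,La20}.

\section{Main results}\label{sec:main}

The local empirical measures $\mu=(\mu^i)_{i\le N}$ of a play form an environment. Our first result compares the three formulations. It does not assume that the play is an equilibrium.

\begin{theorem}\label{thm:equiv}
Under Assumption \ref{ass}, every play satisfies
\[
\av\Big(\big|V^i_\cl-\bar V^i(\mu)\big|+\big|V^i_\ol-\bar V^i(\mu)\big|\Big)\le Cr(\kappa).
\]
In particular $|\eps_\cl-\eps_\ol|\le Cr(\kappa)$.
\end{theorem}

\begin{remark}
The comparisons in \cite{La20,LLF,Dj23} concern sets of limit points. Theorem \ref{thm:equiv} says that, at fixed $N$, the same control processes form an approximate equilibrium in one sense if and only if they do in the other. The average over $i$ cannot be replaced by a maximum, because all players may react to a single one.
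\end{remark}

The second result is the limit theory. It is stated at fixed $N$, since the networks need not converge in any sense.

\begin{theorem}\label{thm:limit}
Let Assumption \ref{ass} hold.

$(i)$ For every play there are distributed controls $\beta$ such that
\[
\Gc(\mu,\beta)\le\min(\eps_\cl,\eps_\ol)+Cr(\kappa).
\]

$(ii)$ Conversely, let $\nu$ be an environment and let $\beta$ be distributed controls. The play on the extended space with $(X_0,W,\alpha):=(\bar X_0,\bar W,\beta)$ satisfies
\[
\Ds(\mu,\nu)+\eps_\cl+\eps_\ol\le C\big(\Gc(\nu,\beta)+r(\kappa)\big).
\]
\end{theorem}

\begin{remark}
In $(ii)$, the information in $\F$ and the variables $U^i$ act as public signals. One can make $\beta$ piecewise constant in time with an arbitrarily small change in $\Gc$. The noises are then recovered step by step from the states and the signals, so that $\alpha$ is a feedback of these.
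\end{remark}

Theorem \ref{thm:limit} bounds the error in the equations of the mean--field game. To bound the distance to a solution, one needs a stability property, but only of the McKean--Vlasov problem. Here is an instance.

\begin{proposition}\label{prop:mono}
Let Assumption \ref{ass} hold with $b^i(t,x,\mu,a)=a$, with $A$ convex, and with $a\mapsto L^i(t,x,\mu,a)+|a|^2/K$ concave. Assume that for some $\eta\ge0$, all $t$ and all $m,m'\in\Pc(E)^N$,
\begin{equation}\label{eq:mono}
\av\big\langle L^i(t,\cdot,(\xi m)^i,\cdot)-L^i(t,\cdot,(\xi m')^i,\cdot),\,m^i-m'^i\big\rangle\le\eta,
\end{equation}
and that the same holds for $(g^i)_{i\le N}$. Let $(\nu^\star,\beta^\star)$ be a mean--field equilibrium on the filtration generated by $B$. Then every play satisfies
\[
\Ds(\mu,\nu^\star)\le C\big(\eps_\cl+\eta+r(\kappa)\big)^{1/2}.
\]
\end{proposition}

\begin{remark}
Take identical players satisfying the Lasry--Lions condition, which is \eqref{eq:mono} for $N=1$ and $\eta=0$. Let $\gamma$ be the operator norm of $\xi-N^{-1}\mathbf 1\mathbf 1^\top$. Then $\av\rho\big((\xi m)^i,N^{-1}\sum_jm^j\big)\le2\gamma$, so that \eqref{eq:mono} holds with $\eta=C\gamma$. Moreover $\kappa\le\gamma+N^{-1/2}$. A $B$--adapted solution of the classical mean--field game, used for every $i$, is a mean--field equilibrium on the network. Hence all closed--loop equilibria converge to it along any sequence of networks with $N\to\infty$ and $\gamma\to0$. This includes regular expanders whose degree grows arbitrarily slowly. On the complete graph and for smooth data, the master equation \cite{CDLL} gives a better exponent than Proposition \ref{prop:mono}.
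\end{remark}

\begin{proposition}\label{prop:cont}
In Assumption \ref{ass}, replace the Lipschitz bound in $\mu$ by $K\varpi(\rho(\mu,\mu'))$, where $\varpi$ is a concave modulus of continuity with $\kappa\le\varpi(\kappa)\le1$. Suppose that each $b^i$ depends on $\mu$ only through its marginal on $\T^d$. Then the closed--loop parts of Theorem \ref{thm:equiv} and of Theorem \ref{thm:limit}.$(i)$ hold with $r(\varpi(\kappa))$ in place of $r(\kappa)$.
\end{proposition}

The last result shows that the parameter $\kappa$ is the right one.

\begin{proposition}\label{prop:sharp}
There is a universal $c>0$ with the following property. Let $\xi$ satisfy Assumption \ref{ass}.$(i)$ and have zero diagonal. For suitable data satisfying Assumption \ref{ass}.$(ii)$ with constant $2$, there is

$(i)$ a play with $\eps_\ol=0$ and $\eps_\cl\ge\frac cN\sum_j\big(\sum_i\xi_{ij}^2\big)^{1/2}$;

$(ii)$ a play with $\eps_\cl=\eps_\ol=0$ and $\inf_\beta\Gc(\mu,\beta)\ge\frac cN\sum_i\big(\sum_j\xi_{ij}^2\big)^{1/2}$;

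$(iii)$ when $\xi$ is the complete graph, a play with $\eps_\cl=0$ and $\eps_\ol\ge cN^{-1/2}$.
\end{proposition}

The lower bounds in $(i)$ and $(ii)$ equal $c\kappa$ on every regular graph, and they are always at least $c\kappa^2/K$. So the errors in Theorem \ref{thm:equiv} and Theorem \ref{thm:limit}.$(i)$ vanish for all games along a sequence of such networks if and only if $\kappa\to0$. We do not know whether the logarithm is needed.

\section{Technical proofs}\label{sec:proofs}

Besides standard stochastic calculus, we use three classical results.
\begin{itemize}
\item \emph{Sudakov--Fernique inequality} \cite[Theorem 7.2.11]{Ve}. If two centred Gaussian processes on a countable set satisfy $\E|S_\theta-S_{\theta'}|^2\le\E|S'_\theta-S'_{\theta'}|^2$ for all $\theta,\theta'$, then $\E\sup S\le\E\sup S'$.
\item \emph{Singular Gronwall lemma} \cite[Lemma 7.1.1]{He}. If a bounded measurable $f\ge0$ satisfies $f(t)\le C_0(T-t)^{-1/2}+C_0\int_t^T(s-t)^{-1/2}f(s)\dd s$ on $[0,T)$, then $f(t)\le C_1(T-t)^{-1/2}$, where $C_1$ depends only on $C_0$ and $T$.
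\item \emph{Minimax theorem} \cite{Si}. For a function on a product of two convex sets, affine and continuous in each variable, $\sup\inf=\inf\sup$ as soon as one of the sets is compact.
\end{itemize}

We first describe the McKean--Vlasov value. The proof of Theorem \ref{thm:limit} requires Lagrange multipliers, so we include them from the start. A system of \emph{prices} is a family $\lambda=(\lambda^i_k)_{i\le N,k\ge1}$ of $[-1,1]$--valued $\F$--progressively measurable processes. It gives player $j$ the additional reward
\[
\Pi^j_t(x,a):=\sum_{k\ge1}k^{-2}\phi_k(x,a)\sum_{i=1}^N\xi_{ij}\lambda^i_k(t),
\]
which is bounded by $2K$ and $2K$--Lipschitz. Given an environment $\nu$, we remove the common noise by a translation and set
\begin{gather*}
\bs^i_t(y,a):=b^i(t,y+\sigma_0B_t,\nu^i_t,a),\qquad
\Ls^i_t(y,a):=L^i(t,y+\sigma_0B_t,\nu^i_t,a)+\Pi^i_t(y+\sigma_0B_t,a),\\
\gs^i(y):=g^i(y+\sigma_0B_T,\nu^i_T)+\Pi^i_T(y+\sigma_0B_T,a_0).
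\end{gather*}
With $\bar Y^i:=\bar X^i-\sigma_0B$, let $\bar J^i_\lambda(\beta^i):=\E\big[\int_0^T\Ls^i_t(\bar Y^i_t,\beta^i_t)\dd t+\gs^i(\bar Y^i_T)\big]$, and let $\bar V^i_\lambda$ be its supremum. For $\lambda=0$ these are $\bar J^i(\nu,\beta^i)$ and $\bar V^i(\nu)$.

\begin{lemma}\label{lem:HJB}
There is a progressively measurable $C^1(\T^d)$--valued process $(v^i_t)_{t<T}$ with bounded gradient, unique up to modification, such that
\begin{equation}\label{eq:mild}
v^i_t=\E\bigg[P_{T-t}\gs^i+\int_t^TP_{s-t}h^i_s\,\dd s\,\bigg|\,\Fc_t\bigg],\qquad
h^i_s(y):=\max_{a\in A}\big\{\bs^i_s(y,a)\cdot\nabla v^i_s(y)+\Ls^i_s(y,a)\big\}.
\end{equation}
It satisfies
\begin{equation}\label{eq:reg}
\|\nabla v^i_t\|_\infty+\|h^i_t\|_\infty\le C,\qquad[\nabla v^i_t]_{1/2}+[h^i_t]_{1/2}\le C(T-t)^{-1/4}.
\end{equation}
Moreover, with $\Theta^i_t(y,a):=h^i_t(y)-\bs^i_t(y,a)\cdot\nabla v^i_t(y)-\Ls^i_t(y,a)\ge0$,
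\begin{equation}\label{eq:verif}
\bar V^i_\lambda=\E\langle v^i_0,m^i_0\rangle,\qquad
\bar J^i_\lambda(\beta^i)=\bar V^i_\lambda-\E\int_0^T\Theta^i_t(\bar Y^i_t,\beta^i_t)\dd t.
\end{equation}
\end{lemma}

\begin{proof}
We drop the index $i$. Taking gradients in \eqref{eq:mild} gives a fixed--point equation for $q=\nabla v$. The maximum in \eqref{eq:mild} is $K$--Lipschitz in $\nabla v$, the function $\gs$ is $C$--Lipschitz, and $\|\nabla p_t\|_{L^1}\le Ct^{-1/2}$. So the map is a contraction for the norm $\sup_te^{\theta t}\operatorname{ess\,sup}\|q_t\|_\infty$, for a large $\theta$ depending on $d$ and $K$. This gives existence, uniqueness and the first bound in \eqref{eq:reg}. The second bound follows from
\[
[\nabla P_t\psi]_{1/2}\le C\min\big(t^{-3/4}\|\psi\|_\infty,\;t^{-1/4}\mathrm{Lip}(\psi)\big).
\]

Conditionally on $\Fc_T$, the process $\bar W$ is a Brownian motion. For a bounded $\Fc_T$--measurable $\psi$ with values in $C(\T^d)$, It\^o's formula therefore gives
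\[
\E\big[\psi(\bar Y_s)\big]=\E\bigg[P_s\psi(\bar Y_0)+\int_0^s\bs_t(\bar Y_t,\beta_t)\cdot\nabla P_{s-t}\psi(\bar Y_t)\dd t\bigg].
\]
Apply this to $\psi=h_s$, integrate in $s$, and add the identity for $\psi=\gs$ and $s=T$. For fixed values of the private variables, $(\bar Y_t,\beta_t)$ is $\Fc_t$--measurable. Hence \eqref{eq:mild} yields
\[
\E\bigg[\gs(\bar Y_T)+\int_0^Th_t(\bar Y_t)\dd t\bigg]=\E\langle v_0,m_0\rangle+\E\int_0^T\bs_t(\bar Y_t,\beta_t)\cdot\nabla v_t(\bar Y_t)\dd t.
\]
That is, $\bar J_\lambda(\beta)=\E\langle v_0,m_0\rangle-\E\int_0^T\Theta_t(\bar Y_t,\beta_t)\dd t$.

It remains to make the last term small. Let $\hat a_t(y)$ be a maximiser in \eqref{eq:mild}, chosen progressively measurable in $(t,\omega)$ and Borel in $y$. Fix a time grid, and let $[t]$ be the last grid point not after $t$. The control $\beta_t:=\hat a_t(\bar Y_{[t]})$ is well defined, interval by interval. Since $\Theta_t(\bar Y_{[t]},\beta_t)=0$, \eqref{eq:reg} gives
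\begin{equation}\label{eq:nearopt}
\Theta_t(\bar Y_t,\beta_t)\le C(T-t)^{-1/4}\big|\bar Y_t-\bar Y_{[t]}\big|^{1/2}.
\end{equation}
The expected integral of the right--hand side vanishes with the mesh.
\end{proof}

\begin{remark}\label{rem:immersion}
Suppose that $\F$ is enlarged without changing the conditional expectations of $\Fc_T$--measurable variables. Then the same $v^i$ solves \eqref{eq:mild}, so $\bar V^i(\nu)$ is unchanged.
\end{remark}

\subsection{Proof of Theorem \ref{thm:equiv}}

Throughout this subsection we fix a play and prices $\lambda$, and we take $\nu=\mu$. The aim is to prove \eqref{eq:verif} approximately when $\bar W^i$ is replaced by $W^i$, on which the environment may depend in an arbitrary way.

\subsubsection{The width of a random field}

Set $\kappa_i^2:=\sum_j(\xi_{ij}^2+\xi_{ji}^2)$, so that $\sum_i\kappa_i^2=2N\kappa^2$ and $N\kappa_i^2\ge1$. For $u\in\R_+^N$, set $\|u\|_\xi^2:=N\sum_iu_i^2\kappa_i^2$.

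A \emph{field} is a bounded random element $\psi=(\psi^i)_{i\le N}$ of $C(\T^d)^N$. Let $S(\psi)$ be the support of its law. For $y\in(\T^d)^N$ and $z\in\R^N$, define
\[
\Phi_\psi(y,z):=\sup_{\chi\in S(\psi)}\sum_{i=1}^Nz_i\chi^i(y_i)=\operatorname*{ess\,sup}_\omega\sum_{i=1}^Nz_i\psi^i(y_i,\omega).
\]
This function is deterministic. In $z$ it is convex, positively homogeneous and Lipschitz.

\begin{definition}
Let $G_1,\dots,G_N$ be independent standard Gaussian variables. The \emph{width} $\w(\psi)$ is the smallest constant such that
\[
\E\big[\Phi_\psi\big(y,(u_iG_i)_{i\le N}\big)\big]\le\w(\psi)\|u\|_\xi\qquad\text{for all }y\in(\T^d)^N\text{ and }u\in\R_+^N.
\]
\end{definition}

If all the $\psi^i$ are bounded by $M$, then $0\le\w(\psi)\le M\sqrt N$. The fields we need will have width of order one.

\begin{lemma}\label{lem:width}
$(i)$ The width is a seminorm, and it satisfies Minkowski's inequality for integrals of fields against deterministic measures. It is invariant under deterministic translations of the space variable. For every $\sigma$--field $\mathcal H$, we have $\w(\E[\psi|\mathcal H])\le\w(\psi)$.

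$(ii)$ Let $\psi$ and $(\chi_k)_{k\ge1}$ be fields, the $\chi_k$ having summable uniform bounds. Assume that for all $\omega,\omega'$ in a set of full measure, all $i$ and all $y\in\T^d$,
\[
|\psi^i(y,\omega)-\psi^i(y,\omega')|^2\le\sum_k|\chi^i_k(y,\omega)-\chi^i_k(y,\omega')|^2.
\]
Then $\w(\psi)\le\sum_k\w(\chi_k)$.

$(iii)$ Let $\zeta^1,\dots,\zeta^N$ be arbitrary $[-1,1]$--valued random variables. The spatially constant fields $(\sum_j\xi_{ij}\zeta^j)_{i}$, $(\sum_j\xi_{ji}\zeta^j)_{i}$ and $(\zeta^1,\dots,\zeta^1)$ have width at most $1$.
\end{lemma}

\begin{proof}
$(i)$ For fixed $(y,z)$, the essential supremum is subadditive, also for integrals by Fubini's theorem. It is positively homogeneous and does not increase under conditional expectation. The symmetry of the $G_i$ gives $\w(-\psi)=\w(\psi)$. Translation invariance holds because $y$ is arbitrary.

$(ii)$ Choose a countable subset $\Omega_0$ of the given set of full measure, such that $\chi_k(\omega)\in S(\chi_k)$ for all $k$ and $\omega\in\Omega_0$, and such that $\psi(\Omega_0)$ is dense in $S(\psi)$. Let $G_{ik}$ be independent standard Gaussian variables. The Sudakov--Fernique inequality gives
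\[
\E\sup_{\omega\in\Omega_0}\sum_iu_iG_i\psi^i(y_i,\omega)\le\E\sup_{\omega\in\Omega_0}\sum_{i,k}u_iG_{ik}\chi^i_k(y_i,\omega)\le\sum_k\w(\chi_k)\|u\|_\xi.
\]

$(iii)$ For the first field, $\Phi(y,z)\le\sum_j|\sum_iz_i\xi_{ij}|$. At $z_i=u_iG_i$, the expectation of this is at most $\sum_j(\sum_iu_i^2\xi_{ij}^2)^{1/2}\le\|u\|_\xi$. The second field is treated in the same way. The third is a special case of the first, since the rows of $\xi$ sum to one.
\end{proof}

\begin{lemma}\label{lem:widthHJB}
We have $\w(\gs)+\w(v_0)\le C$, and $\w(h_t)\le C(T-t)^{-1/2}$ for all $t<T$.
\end{lemma}

\begin{proof}
Let $F_t\in[0,1)^d$ be the fractional part of $\sigma_0B_t$. Write $\partial Z:=Z(\omega)-Z(\omega')$ for any random variable $Z$. By Assumption \ref{ass} and the bound on $\nabla v^i$,
\[
|\partial h^i_t(y)|\le C\bigg(|\partial F_t|+|\partial\nabla v^i_t(y)|+\sum_kk^{-2}\Big|\partial\sum_j\xi_{ij}\phi_k(X^j_t,\alpha^j_t)\Big|+\sum_kk^{-2}\Big|\partial\sum_j\xi_{ji}\lambda^j_k(t)\Big|\bigg).
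\]
The Cauchy--Schwarz inequality gives $(\sum_kk^{-2}|x_k|)^2\le C\sum_k|k^{-5/4}x_k|^2$, and $\sum_kk^{-5/4}<\infty$. Let $f(t)$ be the sum of the widths of the $d$ components of $\nabla v_t$. Parts $(ii)$ and $(iii)$ of Lemma \ref{lem:width} then yield
\begin{equation}\label{eq:wh}
\w(h_t)\le C(1+f(t)),\qquad\text{and in the same way}\qquad\w(\gs)\le C.
\end{equation}
By \eqref{eq:mild}, $\nabla v_t$ is a conditional expectation of integrals of translates of $\gs$ and $h_s$ against the kernels $\nabla p_{T-t}$ and $\nabla p_{s-t}$. Lemma \ref{lem:width}.$(i)$ gives
\[
f(t)\le C(T-t)^{-1/2}+C\int_t^T(s-t)^{-1/2}\big(1+f(s)\big)\dd s.
\]
Since $f\le C\sqrt N$ is bounded, the singular Gronwall lemma gives $f(t)\le C(T-t)^{-1/2}$, with $C$ independent of $N$. Finally $\w(v_0)\le\w(\gs)+\int_0^T\w(h_s)\dd s\le C$.
\end{proof}

\subsubsection{An It\^o formula for anticipating fields}

The next lemma says that, for most $i$, the $i$--th component of a field of bounded width is almost uncorrelated with stochastic integrals against $W^i$. The integrands will contain Girsanov densities, so we must allow them to be unbounded.

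\begin{lemma}\label{lem:convex}
Let $[t_0,t_0+\tau]\subset[0,T]$ and $c_0>0$. On this interval, let $D^i>0$ and $\Gamma^i$ be adapted processes with
\[
\dd D^i_t=H^i_t\cdot\dd W^i_t,\qquad\dd\Gamma^i_t=I^i_t\cdot\dd W^i_t,\qquad\Gamma^i_{t_0}=0,
\]
such that $|H^i_t|^2+|I^i_t|^2\le c_0^2(D^i_t)^2/\tau$ and $\E[(D^i_{t_0})^2]\le c_0^2$. Then for every field $\psi$ and every $\Fc_{t_0}$--measurable $Y\in(\T^d)^N$,
\[
\av\Big|\E\big[\Gamma^i_{t_0+\tau}\,\psi^i(Y^i)\big]\Big|\le C(c_0)\,\w(\psi)\,\kappa.
\]
\end{lemma}

\begin{proof}
Changing the signs of some $I^i$, we may drop the absolute values. Since $\psi\in S(\psi)$ almost surely, it suffices to prove that $\E[\Phi_\psi(Y,\Gamma_{t_0+\tau})]\le C(c_0)\w(\psi)N\kappa$.

\smallskip
\emph{Step 1: comparison with independent variables.} Let $\Phi:\R^N\to\R$ be convex and smooth, with bounded derivatives of all positive orders. Let $\mathsf z^1,\dots,\mathsf z^N$ be independent complex Brownian motions with standard real and imaginary parts. For $\zeta\in\mathbb C^N$, set
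\[
\Psi(t,\zeta):=\E\Big[\Phi\Big(\big(\operatorname{Im}\big[\zeta_i\exp\big(c_0\tau^{-1/2}\mathsf z^i_{t_0+\tau-t}\big)\big]\big)_{i\le N}\Big)\Big].
\]
The argument of $\Phi$ is linear in $\zeta$, so $\Psi(t,\cdot)$ is convex on $\mathbb C^N=(\R^2)^N$. Its gradient is bounded. The process $\zeta_i\exp(c_0\tau^{-1/2}\mathsf z^i)$ is a planar diffusion with generator $\frac{c_0^2}{2\tau}|\zeta_i|^2\Delta_{\zeta_i}$. Therefore
\[
\partial_t\Psi+\frac{c_0^2}{2\tau}\sum_{i=1}^N|\zeta_i|^2\Delta_{\zeta_i}\Psi=0.
\]

Let $\Xi^i:=D^i+\sqrt{-1}\,\Gamma^i$. These are square--integrable martingales, and distinct ones have zero covariation. The $2\times2$ diffusion matrix of $\Xi^i$ has trace at most $c_0^2|\Xi^i|^2/\tau$, so it is dominated by $c_0^2|\Xi^i|^2/\tau$ times the identity. By It\^o's formula and convexity, $\Psi(t,\Xi_t)$ is a supermartingale. Hence
\[
\E\big[\Phi(\Gamma_{t_0+\tau})\,\big|\,\Fc_{t_0}\big]\le\E\big[\Phi\big((D^i_{t_0}\eta_i)_{i\le N}\big)\,\big|\,\Fc_{t_0}\big],\qquad\eta_i:=e^{c_0G_i'}\sin(c_0G_i''),
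\]
where the $G'_i,G''_i$ are standard Gaussian variables, independent of each other and of $\Fc$. By mollification, this holds for every convex Lipschitz $\Phi$. Since $Y$ is $\Fc_{t_0}$--measurable, it also holds for $\Phi=\Phi_\psi(Y,\cdot)$.

\smallskip
\emph{Step 2: return to Gaussian variables.} The $\eta_i$ are independent and symmetric. So we may replace them by $|\eta_i|\operatorname{sgn}(G_i)$, with further independent Gaussian variables $G_i$. Now $\operatorname{sgn}(G_i)=\sqrt{\pi/2}\,\E[G_i|\operatorname{sgn}G_i]$. With $u_i:=D^i_{t_0}|\eta_i|$, Jensen's inequality gives
\[
\E\big[\Phi_\psi(Y,\Gamma_{t_0+\tau})\big]\le2\,\E\big[\Phi_\psi(Y,(u_iG_i)_i)\big]\le2\,\w(\psi)\,\E\|u\|_\xi\le2\,\w(\psi)\Big(N\sum_i\kappa_i^2\,\E[u_i^2]\Big)^{1/2}.
\]
We conclude because $\E[u_i^2]\le c_0^2e^{2c_0^2}$ and $\sum_i\kappa_i^2=2N\kappa^2$.
\end{proof}

\begin{lemma}\label{lem:ito}
For each $i$, let $c^i$ and $\vartheta^i$ be progressively measurable and bounded by $2K$, and set
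\[
Y^i_t:=X^i_0+\int_0^tc^i_q\,\dd q+W^i_t,\qquad Z^i:=\Ec\Big(\int_0^\cdot\vartheta^i_q\cdot\dd W^i_q\Big).
\]
Let $s\in(0,T]$. Let $\psi$ be a field with $\w(\psi)\le M$ and $\|\psi^i\|_\infty+[\psi^i]_{1/2}\le M$ for all $i$. For $t\le s$, define
\[
Q^i_t:=Z^i_t\,P_{s-t}\psi^i(Y^i_t)-\int_0^tZ^i_q\,(c^i_q+\vartheta^i_q)\cdot\nabla P_{s-q}\psi^i(Y^i_q)\,\dd q.
\]
Then $\av\big|\E[Q^i_s-Q^i_0]\big|\le CMr(\kappa)$.
\end{lemma}

For a deterministic $\psi$, each $Q^i$ would be a martingale.

\begin{proof}
Let $t_n:=s(1-2^{-n})$. We estimate each dyadic interval separately.

\smallskip
\emph{Step 1: one interval.} Fix $n$ and set $\tau:=t_{n+1}-t_n$, so that $s-t\in[\tau,2\tau]$ for $t\in[t_n,t_{n+1}]$. For $z\in\R^d$, let
\[
\mathsf p^i_t(z):=p_{s-t}(Y^i_t-Y^i_{t_n}-z),\qquad\mathsf q^i_t(z):=\nabla p_{s-t}(Y^i_t-Y^i_{t_n}-z).
\]
Then $P_{s-t}\psi^i(Y^i_t)=\int\psi^i(Y^i_{t_n}+z)\mathsf p^i_t(z)\dd z$, and the same holds for the gradient with $\mathsf q^i$. The kernels are adapted, so the ordinary It\^o formula applies to them:
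\[
\dd\big(Z^i_t\mathsf p^i_t\big)=Z^i_t(c^i_t+\vartheta^i_t)\cdot\mathsf q^i_t\,\dd t+Z^i_t\big(\mathsf q^i_t+\mathsf p^i_t\vartheta^i_t\big)\cdot\dd W^i_t.
\]
Fubini's theorem now gives
\begin{equation}\label{eq:step}
\E\big[Q^i_{t_{n+1}}-Q^i_{t_n}\big]=\int_{\R^d}\E\bigg[\psi^i(Y^i_{t_n}+z)\int_{t_n}^{t_{n+1}}Z^i_t\big(\mathsf q^i_t(z)+\mathsf p^i_t(z)\vartheta^i_t\big)\cdot\dd W^i_t\bigg]\dd z.
\end{equation}

Fix $z\ne0$, and set $\mathsf e:=z/|z|$ and $\varphi_\tau(z):=\tau^{-d/2}e^{-|z|/\sqrt\tau}$. For $q\in[\tau,2\tau]$ we have $p_q+\sqrt\tau|\nabla p_q|\le C\varphi_\tau$. Also $|x-z|\ge|z|-\mathsf e\cdot x$ for all $x$. Hence
\[
Z^i_t\big|\mathsf q^i_t(z)+\mathsf p^i_t(z)\vartheta^i_t\big|\le\frac C{\sqrt\tau}\,\varphi_\tau(z)\,Z^i_t\exp\Big(\frac{\mathsf e\cdot(Y^i_t-Y^i_{t_n})}{\sqrt\tau}\Big)\le\frac C{\sqrt\tau}\,\varphi_\tau(z)\,D^i_t,
\]
where
\[
D^i_t:=Z^i_{t_n}\,\Ec\Big(\int_{t_n}^\cdot\big(\vartheta^i_q+\tau^{-1/2}\mathsf e\big)\cdot\dd W^i_q\Big)_t.
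\]
The second inequality holds because the two exponentials have the same martingale part, and their finite variation parts are bounded by $C$ on an interval of length $\tau$.

We have $\E[(Z^i_{t_n})^2]\le C$ and $|\vartheta^i+\tau^{-1/2}\mathsf e|\le C\tau^{-1/2}$. So Lemma \ref{lem:convex} applies, with $c_0=C$, to the stochastic integrals in \eqref{eq:step} divided by $\varphi_\tau(z)$. Since $\int\varphi_\tau\le C$, we obtain
\[
\av\big|\E[Q^i_{t_{n+1}}-Q^i_{t_n}]\big|\le CM\kappa.
\]

\emph{Step 2: the remainder.} For $t<s$,
\[
\E|Q^i_s-Q^i_t|\le M\,\E|Z^i_s-Z^i_t|+\E\Big[Z^i_t\big|\psi^i(Y^i_s)-P_{s-t}\psi^i(Y^i_t)\big|\Big]+CM\int_t^s\frac{\dd q}{\sqrt{s-q}}\le CM(s-t)^{1/4},
\]
by the H\"older bound on $\psi^i$. Take $t=t_n$ with $n:=\lceil4\log_2(1/\kappa)\rceil$. The remainder is then at most $CM\kappa$, and Step 1 is used $n$ times.
\end{proof}

\subsubsection{Comparison of the values}

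A \emph{trial} of player $i$ is a triple $(\beta,Y,Z)$, where $\beta$ is a control and $(Y,Z)$ is as in Lemma \ref{lem:ito}, with
\[
c_t+\vartheta_t=\bs^i_t(Y_t,\beta_t).
\]
Its reward is $\mathcal J^i_\lambda:=\E\big[Z_T\big(\int_0^T\Ls^i_t(Y_t,\beta_t)\dd t+\gs^i(Y_T)\big)\big]$. Closed--loop deviations will act through $\vartheta$, and open--loop deviations through $c$.

\begin{proposition}\label{prop:key}
There are numbers $e_i\ge0$ with $\av e_i\le Cr(\kappa)$, such that every trial of player $i$ satisfies
\[
\bigg|\mathcal J^i_\lambda+\E\bigg[Z_T\int_0^T\Theta^i_t(Y_t,\beta_t)\dd t\bigg]-\bar V^i_\lambda\bigg|\le e_i.
\]
\end{proposition}

\begin{proof}
Define $e_i$ as the supremum of the left--hand side over all trials. It suffices to bound the average of the left--hand sides for an arbitrary choice of one trial $(\beta^i,Y^i,Z^i)$ per player.

Apply Lemma \ref{lem:ito} to $\psi=\gs$ with $s=T$ and $M=C$. Apply it also to $\psi=h_s$ with $M=C(T-s)^{-1/2}$, and integrate in $s$. These choices of $M$ are allowed by \eqref{eq:reg} and Lemma \ref{lem:widthHJB}. Since $(\beta^i_t,Y^i_t,Z^i_t)$ is $\Fc_t$--measurable, \eqref{eq:mild} shows that the resulting sum of the terms $\E[Q^i_s-Q^i_0]$ is
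\[
R^i:=\E\bigg[Z^i_T\gs^i(Y^i_T)+\int_0^TZ^i_t\Big(h^i_t(Y^i_t)-\bs^i_t(Y^i_t,\beta^i_t)\cdot\nabla v^i_t(Y^i_t)\Big)\dd t-v^i_0(X^i_0)\bigg].
\]
Thus $\av|R^i|\le Cr(\kappa)$. By the definition of $\Theta^i$ and the martingale property of $Z^i$,
\[
R^i=\mathcal J^i_\lambda+\E\bigg[Z^i_T\int_0^T\Theta^i_t(Y^i_t,\beta^i_t)\dd t\bigg]-\E\big[v^i_0(X^i_0)\big].
\]

It remains to compare $\E[v^i_0(X^i_0)]$ with $\bar V^i_\lambda=\E\langle v^i_0,m^i_0\rangle$. Let $\mathsf s_i\in\{-1,1\}$ be the sign of their difference. The $X^i_0$ are independent, so the usual symmetrisation by an independent copy of $X_0$ gives
\[
\sum_i\big|\E[v^i_0(X^i_0)]-\bar V^i_\lambda\big|\le\E\sup_{\chi\in S(v_0)}\sum_i\mathsf s_i\big(\chi^i(X^i_0)-\langle\chi^i,m^i_0\rangle\big)\le2\,\E\big[\Phi_{v_0}\big(X_0,(\operatorname{sgn}G_i)_i\big)\big],
\]
with $G$ independent of $X_0$. As in Step 2 of Lemma \ref{lem:convex}, this is at most $4\w(v_0)\|\mathbf 1\|_\xi\le CN\kappa$.
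\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:equiv}]
We take $\lambda=0$.

\smallskip
\emph{Closed loop.} To a control $\beta$ of player $i$, associate the trial with $Y:=X^i-\sigma_0B$, $c_t:=\bs^i_t(Y_t,\alpha^i_t)$ and $\vartheta_t:=\bs^i_t(Y_t,\beta_t)-c_t$. We have $\Theta^i\ge0$, with equality along $\beta_t=\hat a^i_t(Y_t)$. So Proposition \ref{prop:key} gives
\[
\Big|\sup_\beta\mathcal J^i_0-\bar V^i(\mu)\Big|\le e_i.
\]
The trial differs from the true deviation only in that it uses $\mu$ instead of $\tilde\mu$, and $\rho(\tilde\mu^j_t,\mu^j_t)\le4\xi_{ji}$. The drifts of $X^j$ under $\PP^{i,\beta}$ and under $Z_T\cdot\PP$ therefore differ by at most $4K\xi_{ji}$. The relative entropy of these two measures is then at most $C\sum_j\xi_{ji}^2\le C\kappa_i^2$. The pathwise rewards differ by at most $C\xi_{ii}$. By Pinsker's inequality, $|V^i_\cl-\sup_\beta\mathcal J^i_0|\le C\kappa_i$, and $\av\kappa_i\le\sqrt2\,\kappa$.

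\smallskip
\emph{Open loop.} To $\beta$, associate the trial with $\vartheta=0$ and $\dd Y_t=\bs^i_t(Y_t,\beta_t)\dd t+\dd W^i_t$. The controls $\beta_t=\hat a^i_t(Y_{[t]})$ satisfy the analogue of \eqref{eq:nearopt}. So we again have $|\sup_\beta\mathcal J^i_0-\bar V^i(\mu)|\le e_i$.

Let $\tilde X$ be the true state after the deviation, and let $\tilde\mu$ now denote the local empirical measures of $(\tilde X,\tilde\alpha)$. Set $z_j(t):=|\tilde X^j_t-X^j_t|+\mathbf 1_{\{j=i\}}$. Then $\rho(\tilde\mu^j_t,\mu^j_t)\le4(\xi z(t))_j$, and
\[
z_j(t)\le C\mathbf 1_{\{j=i\}}+C\int_0^t\big(z_j(s)+(\xi z(s))_j\big)\dd s.
\]
As $\xi$ has non--negative entries, iteration gives $z_j(t)\le C(e^{C\xi})_{ji}$. Hence $\rho(\tilde\mu^i_t,\mu^i_t)\le C(\xi e^{C\xi})_{ii}$. By Gronwall's lemma, the same bound holds for $|\tilde X^i_t-Y_t-\sigma_0B_t|$, and then for $|V^i_\ol-\sup_\beta\mathcal J^i_0|$.

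The eigenvalues of $\xi$ have modulus at most one, and the sum of their squared moduli is at most $\sum_{i,j}\xi_{ij}^2=N\kappa^2$. So $|\operatorname{Tr}\xi^n|\le N\kappa$ for all $n\ge1$, and $\av(\xi e^{C\xi})_{ii}\le C\kappa$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:limit}}

\subsubsection{From Nash equilibria to mean--field equilibria}

We find the distributed controls by duality. Write $J$, $\bar J(\beta)$ and $\bar V$ for the averages over $i$ of $J^i$, $\bar J^i(\mu,\beta^i)$ and $\bar V^i(\mu)$. Equip the set of all $(i,k,t,\omega)$ with the progressive $\sigma$--field and with the finite measure $N^{-1}k^{-2}\pi(\dd t)\PP(\dd\omega)$. For distributed controls $\beta$, set
\[
\mathsf f(\beta)(i,k,t,\omega):=\big\langle\phi_k,(\xi m_t)^i-\mu^i_t\big\rangle(\omega).
\]
Then $\Ds(\mu,\xi m)=\|\mathsf f(\beta)\|_{L^1}$. The prices form the unit ball of $L^\infty$, which is weak--$*$ compact.

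The set of pairs $(\bar J(\beta),\mathsf f(\beta))$ is convex. Indeed, each player can mix two controls by means of $U^i$, and the environment does not change when she does so. The minimax theorem gives
\begin{equation}\label{eq:minimax}
\sup_\beta\big\{\bar J(\beta)-\Ds(\mu,\xi m)\big\}=\inf_\lambda\sup_\beta\big\{\bar J(\beta)+\langle\lambda,\mathsf f(\beta)\rangle\big\}.
\end{equation}
Fix $\lambda$. Exchanging the sums over $i$ and $j$,
\[
\langle\lambda,\mathsf f(\beta)\rangle=\frac1N\sum_{j=1}^N\E\int\Big(\Pi^j_t(\bar X^j_t,\beta^j_t)-\Pi^j_t(X^j_t,\alpha^j_t)\Big)\pi(\dd t).
\]
So the inner supremum in \eqref{eq:minimax} decouples, and it equals
\[
\frac1N\sum_{j=1}^N\bigg(\bar V^j_\lambda-\E\int\Pi^j_t(X^j_t,\alpha^j_t)\pi(\dd t)\bigg).
\]
The actual behaviour $(\alpha^j,X^j-\sigma_0B,1)$ of player $j$ is a trial, with reward $J^j+\E\int\Pi^j_t(X^j_t,\alpha^j_t)\pi(\dd t)$. By Proposition \ref{prop:key}, this reward is at most $\bar V^j_\lambda+e_j$. The inner supremum is thus at least $J-Cr(\kappa)$, and $C$ does not depend on $\lambda$.

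By \eqref{eq:minimax}, after enlarging $C$, there is a $\beta$ with $\bar J(\beta)-\Ds(\mu,\xi m)\ge J-Cr(\kappa)$. For this $\beta$,
\[
\Gc(\mu,\beta)\le\bar V-J+Cr(\kappa)\le\min(\eps_\cl,\eps_\ol)+Cr(\kappa),
\]
where the last step is Theorem \ref{thm:equiv}. This proves $(i)$. \qed

\subsubsection{From mean--field equilibria to Nash equilibria}

Let $\Gc:=\Gc(\nu,\beta)$ and $\bar\mu^i_t:=\sum_j\xi_{ij}\delta_{(\bar X^j_t,\beta^j_t)}$. The representative players are conditionally independent given $\Fc_T$, so a variance computation gives $\E[\rho(\bar\mu^i_t,(\xi m_t)^i)]\le2\kappa_i$. Moreover,
\begin{gather*}
\rho(\mu^i_t,\nu^i_t)\le2\sum_j\xi_{ij}|X^j_t-\bar X^j_t|+\rho\big(\bar\mu^i_t,(\xi m_t)^i\big)+\rho\big((\xi m_t)^i,\nu^i_t\big),\\
|X^i_t-\bar X^i_t|\le K\int_0^t\big(|X^i_s-\bar X^i_s|+\rho(\mu^i_s,\nu^i_s)\big)\dd s.
\end{gather*}
Average over $i$, using the bound on the column sums. Gronwall's lemma gives
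\[
\sup_{t\le T}\av\E|X^i_t-\bar X^i_t|+\Ds(\mu,\nu)\le C(\Gc+\kappa),\qquad\text{hence}\qquad\av\big|J^i-\bar J^i(\nu,\beta^i)\big|\le C(\Gc+\kappa).
\]

Now regard both $\mu$ and $\nu$ as environments on the extended space. By Remark \ref{rem:immersion}, this does not change $\bar V^i(\nu)$. Using the same distributed control in both environments, Gronwall's lemma gives $\av|\bar V^i(\mu)-\bar V^i(\nu)|\le C\Ds(\mu,\nu)$. Consequently $\av(\bar V^i(\mu)-J^i)\le C(\Gc+\kappa)$, and $(ii)$ follows from Theorem \ref{thm:equiv}. \qed

\subsection{Proof of Propositions \ref{prop:mono} and \ref{prop:cont}}

\begin{proof}[Proof of Proposition \ref{prop:mono}]
We view $(\nu^\star,\beta^\star)$ on the space of the play, as functions of $B$ and of the private variables. By Remark \ref{rem:immersion} it is still a mean--field equilibrium. Let $m^\star$ be its conditional laws. Let $\beta$ be given by Theorem \ref{thm:limit}.$(i)$, with conditional laws $m$, and set $\Gc:=\Gc(\mu,\beta)$. Write $\bar J(\nu,\beta)$ for the average reward.

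The dynamics do not depend on the environment, and $\Ds(\nu^\star,\xi m^\star)=0$. Therefore \eqref{eq:mono} gives
\[
\big[\bar J(\nu^\star,\beta^\star)-\bar J(\nu^\star,\beta)\big]+\big[\bar J(\xi m,\beta)-\bar J(\xi m,\beta^\star)\big]\le(1+T)\eta.
\]
The second bracket is at least $\bar J(\mu,\beta)-\bar J(\mu,\beta^\star)-C\Gc\ge-C\Gc$. For the first bracket, apply Lemma \ref{lem:HJB} in the environment $\nu^\star$. By strong concavity, $\Theta^i_t(y,a)\ge|a-\hat a^i_t(y)|^2/K$. So \eqref{eq:verif} shows that $\beta^{\star,i}$ is the feedback $\hat a^i$, and that
\[
\av\E\int_0^T\big|\beta^i_t-\hat a^i_t(\bar Y^i_t)\big|^2\dd t\le C(\Gc+\eta).
\]

Condition on $\Fc_T$, so that $\hat a^i$ becomes deterministic. By Girsanov's theorem, the relative entropy of the law of $\bar Y^i$ with respect to that of $\bar Y^{\star,i}$ is at most $\frac12\E\big[\int_0^T|\beta^i_t-\hat a^i_t(\bar Y^i_t)|^2\dd t\,\big|\,\Fc_T\big]$. If $\mathsf v_i$ is the total variation distance between these two laws, then
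\[
\rho(m^i_t,m^{\star,i}_t)\le C\mathsf v_i+C\,\mathbf 1_{\{t<T\}}\E\big[|\beta^i_t-\hat a^i_t(\bar Y^i_t)|\,\big|\,\Fc_T\big]\qquad\text{for }\pi\text{--a.e. }t.
\]
Pinsker's inequality yields $\Ds(m,m^\star)\le C(\Gc+\eta)^{1/2}$. Finally $\Ds(\mu,\nu^\star)\le\Gc+K\Ds(m,m^\star)$, and $\Gc\le C\Gc^{1/2}$ because $\Gc\le C$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:cont}]
The closed--loop arguments use the Lipschitz property in $\mu$ in two places: in \eqref{eq:wh}, and when $\tilde\mu$ is replaced by $\mu$ in the proof of Theorem \ref{thm:equiv}.

Set $\hat\kappa:=\varpi(\kappa)$ and $\Lambda:=\hat\kappa/\kappa\ge1$. Redefine the width with $\Lambda(\kappa_i+\kappa)$ in place of $\kappa_i$. The fields of Lemma \ref{lem:width}.$(iii)$ now have width at most $1/\Lambda$. Any field bounded by $\hat\kappa$ has width at most $1$, since $\hat\kappa\sum_iu_i\le\|u\|_\xi$.

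By concavity, $\varpi(x)\le\hat\kappa+\Lambda x$. So $g^i$, and the maximum in \eqref{eq:mild} for bounded gradients, are within $C\hat\kappa$ of their inf--convolutions in $\mu$ with $C\Lambda\rho$. These inf--convolutions are $C\Lambda$--Lipschitz in $\mu$, and they keep their Lipschitz constants in the other variables. Hence \eqref{eq:wh} holds for the new width. Lemmas \ref{lem:convex} and \ref{lem:ito} and Proposition \ref{prop:key} then hold with $\hat\kappa$ in place of $\kappa$.

Replacing $\tilde\mu$ by $\mu$ no longer changes any drift, because the two have the same state marginals. It changes the reward of player $i$ by at most $C\varpi(4\xi_{ii})$. By concavity, the average of this over $i$ is at most $C\varpi(4\kappa)\le C\hat\kappa$.
\end{proof}

\appendix
\section{Proof of Proposition \ref{prop:sharp}}

Take $d=1$, $T=2$, $\sigma_0=0$, $g^i=0$, uniform initial laws, and $\phi_k=0$ for $k\ge2$. In $(i)$ and $(iii)$ we use $A:=[0,1]\times[-1,1]$, $\phi_1(x,a):=a_2$, and
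\[
b^i(t,x,\mu,a):=a_1,\qquad L^i(t,x,\mu,a):=\langle\phi_1,\mu\rangle-\theta a_1.
\]
Thus $a_1$ is an effort with unit cost $\theta$, and $a_2$ is a costless transfer to the neighbours. Since $\xi_{ii}=0$, a player receives none of her own transfer.

\medskip
$(i)$ Take $\theta=0$. Let $n_j:=(\sum_l\xi_{lj}^2)^{1/2}$, and ignore the indices $j$ with $n_j=0$. Player $j$ uses
\[
\alpha^j_t:=\big(0,\;\mathbf 1_{\{t>1\}}\operatorname{sgn}S_j\big),\qquad S_j:=\frac1{n_j}\sum_l\xi_{lj}(X^l_1-X^l_0).
\]
Then $J^i=0$. An open--loop deviation does not change the reward of the deviator, so $\eps_\ol=0$. If player $i$ deviates in closed loop to effort $1$ on $[0,1]$, then $S_j$ is Gaussian with variance $1$ and mean $\xi_{ij}/n_j\in[0,1]$. Hence $\E[\operatorname{sgn}S_j]\ge\xi_{ij}/(2n_j)$, and
\[
\eps_\cl\ge\frac1{2N}\sum_{i,j}\frac{\xi_{ij}^2}{n_j}=\frac1{2N}\sum_jn_j.
\]

$(ii)$ Let $A$ be a singleton, $b^i=L^i=0$ and $\phi_1(x):=\cos(2\pi x)/(2\pi)$. Both regrets vanish, and $\langle\phi_1,m^j_T\rangle=0$ for all $j$. The variables $\phi_1(X^j_T)$ are independent, identically distributed and symmetric. Khintchine's inequality gives
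\[
\Gc(\mu,\beta)\ge\av\E\Big|\sum_j\xi_{ij}\phi_1(X^j_T)\Big|\ge\frac cN\sum_i\Big(\sum_j\xi_{ij}^2\Big)^{1/2}.
\]

$(iii)$ Let $\xi_{ij}=1/(N-1)$ for $i\ne j$, and take $\theta:=1/(2\sqrt N)$. Set
\[
S_t:=\frac1{\sqrt N}\sum_{l=1}^N(X^l_t-X^l_0-t),\qquad\tau:=1\wedge\inf\{t:|S_t|=1\},\qquad
\alpha^j_t:=\Big(\mathbf 1_{\{t\le\tau\}},\;\mathbf 1_{\{t>1\}}\big(\tfrac12S_\tau+\theta\tau\big)\Big).
\]
If one player deviates in closed loop to an effort process $\beta$, then $S$ has drift $2\theta(\beta_t-1)$ on $[0,\tau]$. Her reward is
\[
\E\bigg[\frac12S_\tau+\theta\tau-\theta\int_0^2\beta_t\,\dd t\bigg]=-\theta\,\E\int_\tau^2\beta_t\,\dd t\le0,
\]
with equality for the prescribed effort. So $\eps_\cl=0$. In open loop, she keeps the transfers when she makes no effort, and so gains $\theta\E[\tau]$. Under $\PP$, the process $S$ is a standard Brownian motion up to $\tau$, so $\E[\tau]$ is a positive universal constant. \qed

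\end{document}
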